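\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Efficient Kernel Minimum Distance Estimation and Testing without the Rank Condition}
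\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chamberlain's efficiency bound for conditional moment restrictions requires a Jacobian of full rank. We remove this requirement. One data-driven procedure, built on the Kernel Minimum Distance criterion, converts the sample into an approximately Gaussian vector whose mean lies on a known, possibly singular, surface. Given a fourth-moment bound, it yields confidence intervals and specification tests that are valid at every sample size, with no identification assumption. In analytic models the conversion loses no information asymptotically whenever the parameter can be estimated consistently. This covers Jacobians of any rank, identification at any order, and nearly weak identification at any rate, none of which needs to be known. The efficiency bound is the minimax risk of a finite-dimensional curved Gaussian experiment. It is attained for every bounded loss, up to an arbitrarily small proportional change in the sample size and in the radius of the neighborhood. No smoothness in the conditioning variables is needed.

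\medskip
\noindent\textbf{Keywords:} Conditional Moment Restrictions, Kernel Minimum Distance, Semiparametric Efficiency, Singular Identification

\noindent\textbf{JEL Classification Number:} C12; C13; C14; C26.
\end{abstract}

\section{Introduction}

Many econometric models say only that a known residual $\rho(Z,\theta)\in\R^q$ is unpredictable at the true value of a parameter $\theta\in\Theta\subset\R^p$:
\begin{equation}\label{cmr}
\E[\rho(Z,\theta_0)\mid X]=0\quad\text{almost surely}.
\end{equation}
How accurately can $\theta_0$ be estimated from this information, and how well can \eqref{cmr} be tested? Write $m(\theta)=\E[\rho(Z,\theta)\mid X]$, let $J$ be its Jacobian at $\theta_0$, and let $\Sigma$ be the conditional variance of the residual. Chamberlain (1987) showed that the smallest asymptotic variance is the inverse of $\E[J'\Sigma^{-1}J]$. Estimators attaining it include those of Newey (1990), Donald, Imbens and Newey (2003), Kitamura, Tripathi and Ahn (2004), Lavergne and Patilea (2013), and Bennett and Kallus (2023). Following Bierens (1982) and Dom\'inguez and Lobato (2004), Li, Lu and Song (2026) derive a globally consistent estimator and an omnibus test from a single Kernel Minimum Distance (KMD) criterion. They reach efficiency by a further Newton step.

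This theory needs $\E[J'\Sigma^{-1}J]$ to be invertible, which identification does not imply. A model can be identified only through second or higher derivatives (Sargan, 1983; Dovonon and Renault, 2013). Its Jacobian can also be close to singular relative to the sample size (Andrews and Cheng, 2012; Antoine and Renault, 2012). The Engel curves of Li, Lu and Song are a case in point, since their equivalence scale loses identification as the quadratic coefficients approach zero. In such models rates differ across directions, limits need not be normal, and the researcher seldom knows which case applies.

We give an efficiency bound for all these cases and one procedure that attains it. The procedure uses the KMD criterion on a small block of the data to confine the parameter to a short window. It then evaluates the embedded moments of the remaining data at one point of that window. In total variation, the resulting vector is close to $N(v(\theta),I)$, where the function $v$ is computed from the block. Nothing is linearized, so no derivative, rank or rate is estimated. Our main results are as follows.
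\begin{enumerate}
\item Intervals and tests designed for this Gaussian model, with a level correction, are valid for the original data at every sample size. No identification assumption is needed (Theorem \ref{thm:valid}).
\item Under standard bounds on conditional moments, the Gaussian model retains all the information in the sample, to first order (Theorem \ref{thm:main}). Rules that are minimax for it are therefore locally asymptotically minimax in the semiparametric model, for every bounded loss. This holds in every point-identified analytic model and in every smooth model identified at some finite order.
\item The same conclusion holds along drifting sequences in analytic families whenever consistent estimation is possible. Its identification condition cannot be weakened (Proposition \ref{prop:necessary}).
\item The associated specification test is omnibus and attains the maximin power bound against any prescribed finite set of local departures (Theorems \ref{thm:size} and \ref{thm:power}).
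\end{enumerate}
The bound is finite-dimensional. However severe the singularity, finitely many instruments carry all the local information. There may be more than $p$ of them.

Two lines of research are closest to ours. The first treats particular patterns of identification. Rotnitzky et al.\ (2000) study likelihoods whose information matrix has rank deficiency one. Dovonon and Hall (2018) and Kruiniger (2026) derive limits for the generalized method of moments (GMM) under second-order identification, and Kruiniger finds that the best weight matrix differs across components. Dovonon and Gospodinov (2024) test conditional restrictions under second-order identification. For efficiency, Dovonon and Atchad\'e (2020) bound the risk for a transformed parameter when the deficiency is one and the order is two or three. Dovonon, Atchad\'e and Doko Tchatoka (2025) obtain bounds for finitely many moments of mixed strength, and Antoine and Lavergne (2014) estimate semi-strongly identified conditional models. In these last two settings the estimator is normal after rescaling. Watanabe (2009) develops Bayesian asymptotics for singular analytic likelihoods, and Yang and Wu (2026) obtain exact minimax risks near nonidentification in likelihood models. We know of no earlier efficiency theorem for conditional or unconditional moment restrictions that allows an arbitrary, unknown singularity.

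The second line concerns weak identification, where no estimator is consistent (Kaji, 2021). Andrews and Mikusheva (2022) show that the limit experiment then contains an unknown mean function. We use the fact that, once the parameter is confined to a shrinking set, the increments of this function are estimated with negligible error. What remains is a curved Gaussian model of the kind that Andrews and Mikusheva (2016) take as their starting point.

Several of our tools are borrowed. Localization by a pilot sample and comparison of experiments by Markov kernels come from Le Cam (1986); see also Nussbaum (1996). The regularized weighting is that of Carrasco and Florens (2000) and Bennett and Kallus (2023). Finite dimensionality follows from the division argument of Hironaka and Grauert (see Grauert, 1972). The aim of combining finite-sample validity with efficiency follows Romano and Wolf (2000).

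Section \ref{sec:est} describes the identification conditions, the procedure and the efficiency theorem. Section \ref{sec:test} treats specification testing, and Section \ref{sec:con} concludes. All proofs are in Appendix \ref{app}.

\textsc{Notation}. We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|_r$ for an $L^r$ norm, and $\|\cdot\|$ for a Hilbert or Hilbert--Schmidt norm. Total variation distance is $\TV$, and $d_H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. Thus $\TV(P^{\otimes N},Q^{\otimes N})\le\sqrt N\,d_H(P,Q)$. Rules may be randomized, and Markov kernels never depend on the unknown parameter. The positive constants $c,C$ may change from line to line.

\section{Estimation}\label{sec:est}

\subsection{Identification Strength via RKHS Embedding}

To treat estimation and testing together, we allow \eqref{cmr} to fail by a drift $\delta(X)/\sqrt n$ from a given set $\cD$. For estimation, take $\cD=\{0\}$.

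\begin{assumption}\label{a:basic}
(i) The observations $W_i=(Z_i,X_i)$ are i.i.d.\ in a product of Polish spaces, and $\Theta\subset\R^p$ is compact.

(ii) The residual is Borel. For some Borel function $B$, $|\rho(z,\theta)|\le B(z)$ and $|\rho(z,\theta)-\rho(z,\theta')|\le B(z)|\theta-\theta'|$.

(iii) The kernel $k$ is continuous and positive definite, $|k|\le1$, and $\iint k\,d\nu\,d\nu>0$ for every nonzero finite signed measure $\nu$.

(iv) A constant $C_0$ is given. The set $\cD$ is finite, contains $0$, and consists of Borel functions of $x$ with values in $\R^q$ that are bounded by $C_0$.
\end{assumption}

The model imposes no identification:
\[
\cM_n=\bigl\{(Q,\theta,\delta):\ \theta\in\Theta,\ \delta\in\cD,\ \E_QB^4\le C_0,\ \E_Q[\rho(Z,\theta)\mid X]=\delta(X)/\sqrt n\bigr\}.
\]
Let $\cH$ be the reproducing kernel Hilbert space (RKHS) of $K=kI_q$. Put
\[
\Phi(W,\theta)=K(\cdot,X)\rho(Z,\theta),\qquad \mu_Q(\theta)=\E_Q\Phi(W,\theta).
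\]
The population KMD criterion is $\|\mu_Q(\theta)\|^2$.

Efficiency is assessed near a sequence of laws $P_n$, which may be constant and which our procedure does not know. The neighborhoods are fully nonparametric:
\[
\cB_n(M)=\{(Q,\theta,\delta)\in\cM_n:\ d_H(Q,P_n)\le M/\sqrt n\}.
\]
The remaining assumptions restrict only the center $P_n$.

\begin{assumption}\label{a:center}
We have $(P_n,\theta_n,0)\in\cM_n$, and $X$ has the same law $P_X$ under every $P_n$. Moreover, $\E_{P_n}[B^4\mid X]\le C_0/2$, and $\Sigma_n(\theta):=\operatorname{Var}_{P_n}(\rho(Z,\theta)\mid X)\succeq c_0I_q$ for all $\theta\in\Theta$, where $c_0>0$. The matrices $\Sigma_n:=\Sigma_n(\theta_n)$ converge in $P_X$-probability to some $\Sigma$.
\end{assumption}

Regard $m_n(\theta)=\E_{P_n}[\rho(Z,\theta)\mid X]$ as an element of $L^4(P_X;\R^q)$, and define $Tf=\E[K(\cdot,X)f(X)]$. Then $\langle h,Tf\rangle=\E[h'f]$ for $h\in\cH$, and $\|Tf\|\le\|f\|_2$. Assumption \ref{a:basic}(iii) makes $T$ injective, so $\cH$ is dense in $L^2(P_X;\R^q)$.

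\begin{assumption}\label{a:finite}
There is $c_1>0$ such that the following hold for large $n$.

(i) $\|Tm_n(\theta)\|\ge c_1\|m_n(\theta)\|_4$ for all $\theta\in\Theta$.

(ii) For some $d\ge1$, there are $q\times d$ matrices of functions $V_n\to V$ in $L^4(P_X)$, where $V$ has linearly independent columns, and vectors $b_n(\theta)\in\R^d$, such that
\[
\|m_n(\theta)-V_nb_n(\theta)\|_2\le c_1^{-1}|\theta-\theta_n|\,\|m_n(\theta)\|_2\quad\text{whenever }|\theta-\theta_n|\le c_1.
\]
\end{assumption}

This is not a rank condition, because the map $b_n$ may be arbitrarily degenerate. In analytic models it holds automatically. We call a Banach-valued map analytic if it is locally given by an absolutely convergent power series.

\begin{proposition}\label{prop:finite}
Under Assumptions \ref{a:basic} and \ref{a:center}, each of the following implies Assumption \ref{a:finite}.

(a) $m_n(\theta)=f(\theta,\tau_n)$, where $\tau_n$ lies in a compact set $\mathcal T\subset\R^r$, the sequence $(\theta_n,\tau_n)$ converges, and $f$ is analytic from a neighborhood of $\Theta\times\mathcal T$ into $L^4(P_X;\R^q)$.

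(b) $(P_n,\theta_n)=(P,\theta_0)$ is fixed. For some integer $L\ge1$, the map $m$ is $C^{L+1}$ from a neighborhood of $\theta_0$ into $L^4(P_X;\R^q)$, and $\|m(\theta)\|_2\ge c|\theta-\theta_0|^L$ on $\Theta$.
\end{proposition}

For fixed $P$, condition (a) holds if $\rho(z,\cdot)$ extends holomorphically to a complex neighborhood of $\Theta$ with an envelope in $L^4(P)$. Polynomial, exponential, logistic and Box--Cox residuals qualify, given enough moments. Convergence of $(\theta_n,\tau_n)$ can always be arranged along subsequences. The usual regular model is case (b) with $L=1$.

Our only identification condition is that the parameter values which fit within sampling error form a shrinking set.

\begin{assumption}\label{a:id}
For every $R>0$, $D_n(R):=\diam\{\theta\in\Theta:\|m_n(\theta)\|_2\le R/\sqrt n\}\to0$.
\end{assumption}

For fixed $P$ this is point identification, by compactness and continuity. In general it is necessary for consistency.

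\begin{proposition}\label{prop:necessary}
Suppose Assumptions \ref{a:basic}--\ref{a:finite} hold and Assumption \ref{a:id} fails. Then there are $R,c>0$ such that, for infinitely many $n$, every estimator $\check\theta$ satisfies $\sup_{\cB_n(R)}Q(|\check\theta-\theta|\ge c)\ge c$.
\end{proposition}

\subsection{The KMD Reduction}

Fix $\kappa_0\ge4$ and a sequence $\bar\kappa_n\to\infty$ with $\bar\kappa_n\le n^{1/25}$. The sequence may diverge arbitrarily slowly. Let $\cK_n$ be the set of powers of two in $[\kappa_0,\bar\kappa_n]$. Assign disjoint blocks of observations to the \emph{stages} $\kappa\in\cK_n$, with $n_1=\lfloor n/\kappa\rfloor$ observations in the block of stage $\kappa$. The \emph{main sample} of that stage consists of the $n_2\ge(1-2/\kappa)n$ observations outside the blocks of all stages $\kappa'\ge\kappa$.

Write $\wt\E$ for the average over the current block, and $\bar\mu(\theta)$ for the average of $\Phi(W,\theta)$ over the main sample. Visit the stages in decreasing order of $\kappa$.
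\begin{enumerate}
\item Compute $\wt\mu(\theta)=\wt\E\Phi(W,\theta)$, a KMD estimate $\wt\theta\in\arg\min_\Theta\|\wt\mu(\theta)\|$, and the two windows
\[
\wt\Theta=\{\theta:\|\wt\mu(\theta)\|\le\kappa/\sqrt n\},\qquad
\wt\Theta^+=\{\theta:\|\wt\mu(\theta)\|\le\kappa^3/\sqrt n\}.
\]
\item If $\wt\Theta$ is empty or $\diam\wt\Theta^+\le\kappa^{-3}$, stop and set $\wh\kappa=\kappa$. Otherwise go to the next stage. If no stage stops, the procedure is \emph{inconclusive}.
\item On stopping with $\wt\Theta\neq\emptyset$, let $\wt\cH$ be the span of the functions $K(\cdot,X_i)a$, with $a\in\R^q$ and $i$ in the block. Let $\Pi$ be the orthogonal projection onto $\wt\cH$. On this finite-dimensional space define
\[
\wt\Omega=\wt\E[\Phi(W,\wt\theta)\otimes\Phi(W,\wt\theta)],\qquad A=(\wt\Omega+\kappa^{-1}I)^{-1/2}.
\]
Draw an independent standard normal vector $\xi$ in $\wt\cH$ and return
\begin{align*}
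Y&=A\bigl\{\sqrt{n_2}\,\Pi\bar\mu(\wt\theta)+\kappa^{-1/2}\xi\bigr\},\\
v(\theta,\delta)&=\sqrt{n_2}\,A\bigl\{\wt\mu(\wt\theta)-\wt\mu(\theta)+n^{-1/2}\wt\E[K(\cdot,X)\delta(X)]\bigr\}.
\end{align*}
\end{enumerate}
The \emph{working model} holds the blocks fixed and postulates
\begin{equation}\label{working}
Y\sim N(v(\theta,\delta),I),\qquad(\theta,\delta)\in\wt\Theta\times\cD.
\end{equation}
It has no nuisance parameter. The block is too small to estimate $\mu_Q$ to order $n^{-1/2}$, but $v$ uses only increments of $\mu_Q$ across a short window, and these it estimates well. We call the expected loss of a rule under \eqref{working} its \emph{working risk}.

To measure the error of \eqref{working}, fix the true triple $(Q,\theta,\delta)$. Set $e_\kappa=1$ if $\theta\notin\wt\Theta$. If $\theta\in\wt\Theta$ and $\diam\wt\Theta^+\le\kappa^{-3}$, let $e_\kappa$ be the total variation distance between the law of $Y$ given the blocks of stages $\kappa'\ge\kappa$ and $N(v(\theta,\delta),I)$. Otherwise set $e_\kappa=0$.

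\begin{theorem}\label{thm:valid}
Under Assumption \ref{a:basic}, there is a constant $C_1$, depending only on $p$ and $C_0$, such that the following hold for every $n$ and every $(Q,\theta,\delta)\in\cM_n$.

(i) $\E_Qe_\kappa\le C_1/\kappa$ for each $\kappa\in\cK_n$.

(ii) Let $\gamma\in(0,1)$ and $\kappa_0\ge2C_1/\gamma$, and consider a loss with values in $[0,1]$. Suppose a rule has zero loss when the procedure is inconclusive. Suppose its working risk at $(\theta,\delta)$ is at most $\gamma-2C_1/\wh\kappa$ whenever the procedure stops with $\theta\in\wt\Theta$. Then its risk under $Q$ is at most $\gamma$.
\end{theorem}

\subsection{The Efficiency Bound and Its Attainment}

If necessary, append the same elements of $\cD$ to $V_n$ and $V$, so that the columns of $V$ remain independent and their span contains $\cD$. Pad $b_n$ with zeros and let $d$ denote the new dimension. Write $\delta=Vc_\delta$ and define
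\[
m_n(\theta,\delta)=m_n(\theta)-\frac{\delta}{\sqrt n},\qquad
b_n(\theta,\delta)=b_n(\theta)-\frac{c_\delta}{\sqrt n},\qquad
\cI_n=\E[V_n'\Sigma_n^{-1}V_n].
\]
Given $\eps\in(0,1)$ and a radius $M_n$, put $n_\eps=\lfloor(1-\eps)n\rfloor$ and
\[
\cS_n=\bigl\{(\theta,\delta)\in\Theta\times\cD:\ \sqrt n\,\|\Sigma_n^{-1/2}m_n(\theta,\delta)\|_2\le(2+\eps)M_n\bigr\}.
\]
The experiment that replaces Chamberlain's bound is
\begin{equation}\label{bound}
\cG_n:\qquad N\bigl(\sqrt{n_\eps}\,\cI_n^{1/2}b_n(\theta,\delta),\,I_d\bigr),\qquad(\theta,\delta)\in\cS_n.
\end{equation}
It describes the sample moments formed with the $d$ instruments $\Sigma_n^{-1}V_n$.

\begin{theorem}\label{thm:main}
Under Assumptions \ref{a:basic}--\ref{a:id}, there is a sequence $M_n\to\infty$ with $M_n\le\bar\kappa_n^2$ such that the following hold for every $\eps\in(0,1)$.

(i) \emph{(Bound.)} For $(\theta,\delta)\in\cS_n$ and large $n$ there are laws $Q_{\theta,\delta}$ with $(Q_{\theta,\delta},\theta,\delta)\in\cB_n((1+\eps)M_n)$. A Markov kernel maps the law \eqref{bound} to within $o(1)$ of $Q_{\theta,\delta}^{\otimes n_\eps}$ in total variation, uniformly on $\cS_n$.

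(ii) \emph{(Attainment.)} The following event has $Q$-probability tending to one, uniformly over $\cB_n(M_n)$. The procedure stops with $\wh\kappa\ge c\sqrt{M_n}$, the true parameter lies in $\wt\Theta$, and $\wt\Theta\times\cD\subset\cS_n$. Moreover, a Markov kernel maps the law \eqref{working} to within $o(1)$ of the law \eqref{bound} in total variation, uniformly on $\wt\Theta\times\cD$.
\end{theorem}

Thus $n$ observations produce the working model, the working model can simulate $\cG_n$, and $\cG_n$ can simulate $(1-\eps)n$ observations from a least favorable family. The kernels may depend on $P_n$. They are used only in proofs, and the statistician needs only \eqref{working}.

\begin{corollary}\label{cor:minimax}
In the setting of Theorem \ref{thm:main}, let $\ell_n(a,\theta,\delta)$ be any measurable losses with values in $[0,1]$. Let $\mathcal R_n$ be the minimax risk in $\cG_n$. Let $\wh a$ be a rule whose maximal working risk is within $o(1)$ of the minimax risk in \eqref{working}. Then
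\[
\sup_{\cB_n(M_n)}\E_Q\ell_n(\wh a,\theta,\delta)-o(1)\ \le\ \mathcal R_n\ \le\
\inf_{\check a}\sup_{\cB_n((1+\eps)M_n)}\E_Q\ell_n(\check a,\theta,\delta)+o(1).
\]
The infimum is over all rules based on $n_\eps$ observations, including those that know $P_n$.
\end{corollary}

A loss for estimation normally involves the rate of convergence, which is unknown here. Confidence intervals avoid that choice. We follow the fixed-length approach of Donoho (1994) and Armstrong and Koles\'ar (2021). Take $\cD=\{0\}$, a continuous $\psi:\Theta\to\R$, and $\kappa_0\ge2C_1/\gamma$. Consider all pairs of a rule $\wh\psi$ and a radius $\wh r$ such that, in the working model,
\[
\sup_{\theta\in\wt\Theta}\Pr\{|\wh\psi-\psi(\theta)|>\wh r\}\le\gamma-2C_1/\wh\kappa.
\]
Select a pair whose radius is within $e^{-n}$ of the infimum.\footnote{To make the selection measurable, we use rational radii, and rules that are polynomials with rational coefficients in the coordinates of $Y$ and an independent uniform variable. These polynomials are dense in $L^2$ under $N(0,I)$. They therefore approximate any randomized rule in probability, uniformly over compact sets of means. For tests we truncate them to $[0,1]$.} If there is no working model, set $\wh r=\infty$.

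\begin{corollary}\label{cor:ci}
(i) Under Assumption \ref{a:basic}, $Q(|\wh\psi-\psi(\theta)|\le\wh r)\ge1-\gamma$ for every $n$ and every $(Q,\theta,0)\in\cM_n$.

(ii) In the setting of Theorem \ref{thm:main}, suppose that estimators $\check\psi$ based on $n_\eps$ observations and numbers $r_n$ satisfy
\[
\sup_{\cB_n((1+\eps)M_n)}Q(|\check\psi-\psi(\theta)|>r_n)\le\gamma-\eps.
\]
Then $\inf_{\cB_n(M_n)}Q(\wh r\le r_n+2e^{-n})\to1$.
\end{corollary}

The interval thus adapts to both the rate and the leading constant, separately for each functional.

\begin{remark}[Special cases]
Take $\cD=\{0\}$.

(a) In a regular model, $V=J$ and $b(\theta)=\theta-\theta_0$. Then $\cG_n$ is a linear Gaussian shift, and $\cI_n$ is Chamberlain's information matrix.

(b) If $p=1$ and $m(\theta)=(\theta-\theta_0)^Lg+O(|\theta-\theta_0|^{L+1})$ with $g\ne0$, the optimal instrument is $\Sigma^{-1}g$. The bound is given by $N(\sqrt{n_\eps\cI_n}\,(\theta-\theta_0)^L,1)$.

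(c) Let $p=2$ and $m(\theta)=\sum_{j=0}^3\theta_1^j\theta_2^{3-j}g_j$, with linearly independent $g_j$. All first and second derivatives vanish at the true value $0$. The experiment $\cG_n$ uses four instruments for two parameters.

(d) In a linear instrumental variables model, let the first stages be $\tau_{nj}\pi_j(X)$, with linearly independent $\pi_j$ and bounded $\tau_{nj}$. Proposition \ref{prop:finite}(a) applies whatever the shape of the $\pi_j$. Assumption \ref{a:id} holds if $\sqrt n|\tau_{nj}|\to\infty$ for each $j$, at arbitrary and possibly different rates.
\end{remark}

\begin{remark}[Scope]
The radius $M_n$ can be made to diverge as slowly as desired through $\bar\kappa_n$, so the neighborhoods shrink at nearly the rate $n^{-1/2}$. The constant $C_1$ enters only through the finite-sample guarantee, for which some restriction such as $C_0$ is unavoidable (Bahadur and Savage, 1956). We have not optimized $C_1$ or the exponents, and we make no claim about small-sample efficiency. The procedure also requires a global search over $\Theta$ and the solution of a Gaussian minimax problem. Elliott, M\"uller and Watson (2015) give numerical methods for problems of this type.
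\end{remark}

\section{Specification Testing}\label{sec:test}

\subsection{Test Statistic}

The null hypothesis $\mathbb H_0$ is that \eqref{cmr} holds for some $\theta_0\in\Theta$. Let the nonempty set $\cD\setminus\{0\}$ list the local departures against which power is most wanted, and take $\kappa_0\ge2C_1/\gamma$.

Our test $\wh\varphi$ rejects if the procedure stops with $\wt\Theta=\emptyset$, that is, if the minimized KMD criterion on the block is too large. It accepts if the procedure is inconclusive. Otherwise it is a function of $Y$. Among tests whose working level on $\wt\Theta\times\{0\}$ is at most $\gamma-2C_1/\wh\kappa$, it maximizes to within $1/n$ the minimal working power on $\wt\Theta\times(\cD\setminus\{0\})$.

\subsection{Behavior Under the Null and Under Fixed Alternatives}

\begin{theorem}\label{thm:size}
Under Assumption \ref{a:basic}, $\E_Q\wh\varphi\le\gamma$ for every $n$ and every $(Q,\theta,0)\in\cM_n$. If $Q$ is a fixed law that violates $\mathbb H_0$ and $\E_QB^2<\infty$, then $\E_Q\wh\varphi\to1$.
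\end{theorem}

The projected kernel of Li, Lu and Song (2026) accounts for estimation by inverting a Gram matrix of scores, which is singular when the rank condition fails. Here the surface $\{v(\theta,0):\theta\in\wt\Theta\}$ takes the place of the score space.

\subsection{Behavior Under Local Alternatives}

\begin{theorem}\label{thm:power}
In the setting of Theorem \ref{thm:main}, let $\check\varphi$ be any sequence of tests based on $n_\eps$ observations. Suppose that, on $\cB_n((1+\eps)M_n)$, its rejection probability is at most $\gamma-\eps$ when $\delta=0$ and at least $\beta_n$ when $\delta\neq0$. Then
\[
\inf\{\E_Q\wh\varphi:(Q,\theta,\delta)\in\cB_n(M_n),\ \delta\ne0\}\ge\beta_n-o(1).
\]
\end{theorem}

The competitor may know $P_n$ and need only be valid near it, whereas $\wh\varphi$ is valid on the whole null model.

\section{Conclusion}\label{sec:con}

Efficient use of a conditional moment restriction does not require a Jacobian of full rank. In analytic models, consistent estimability already makes the problem locally equivalent to a finite-dimensional Gaussian experiment with a known mean function. The KMD criterion recovers that experiment without knowledge of the singularity. The resulting intervals and tests remain valid when identification fails altogether. We make no efficiency claim in that last case.

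\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Andrews, D. W. K. and X. Cheng (2012). Estimation and inference with weak, semi-strong, and strong identification. \emph{Econometrica} 80, 2153--2211.

Andrews, I. and A. Mikusheva (2016). A geometric approach to nonlinear econometric models. \emph{Econometrica} 84, 1249--1264.

Andrews, I. and A. Mikusheva (2022). Optimal decision rules for weak GMM. \emph{Econometrica} 90, 715--748.

Antoine, B. and P. Lavergne (2014). Conditional moment models under semi-strong identification. \emph{Journal of Econometrics} 182, 59--69.

Antoine, B. and E. Renault (2012). Efficient minimum distance estimation with multiple rates of convergence. \emph{Journal of Econometrics} 170, 350--367.

Armstrong, T. B. and M. Koles\'ar (2021). Sensitivity analysis using approximate moment condition models. \emph{Quantitative Economics} 12, 77--108.

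Bahadur, R. R. and L. J. Savage (1956). The nonexistence of certain statistical procedures in nonparametric problems. \emph{Annals of Mathematical Statistics} 27, 1115--1122.

Bennett, A. and N. Kallus (2023). The variational method of moments. \emph{Journal of the Royal Statistical Society B} 85, 810--841.

Bierens, H. J. (1982). Consistent model specification tests. \emph{Journal of Econometrics} 20, 105--134.

Carrasco, M. and J.-P. Florens (2000). Generalization of GMM to a continuum of moment conditions. \emph{Econometric Theory} 16, 797--834.

Chamberlain, G. (1987). Asymptotic efficiency in estimation with conditional moment restrictions. \emph{Journal of Econometrics} 34, 305--334.

Dom\'inguez, M. A. and I. N. Lobato (2004). Consistent estimation of models defined by conditional moment restrictions. \emph{Econometrica} 72, 1601--1615.

Donald, S. G., G. W. Imbens and W. K. Newey (2003). Empirical likelihood estimation and consistent tests with conditional moment restrictions. \emph{Journal of Econometrics} 117, 55--93.

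Donoho, D. L. (1994). Statistical estimation and optimal recovery. \emph{Annals of Statistics} 22, 238--270.

Dovonon, P. and Y. F. Atchad\'e (2020). Efficiency bounds for semiparametric models with singular score functions. \emph{Econometric Reviews} 39, 612--648.

Dovonon, P., Y. F. Atchad\'e and F. Doko Tchatoka (2025). Efficiency bounds for moment condition models with mixed identification strength. \emph{Journal of Econometrics} 248, 105723.

Dovonon, P. and N. Gospodinov (2024). Specification testing for conditional moment restrictions under local identification failure. \emph{Quantitative Economics} 15, 849--891.

Dovonon, P. and A. R. Hall (2018). The asymptotic properties of GMM and indirect inference under second-order identification. \emph{Journal of Econometrics} 205, 76--111.

Dovonon, P. and E. Renault (2013). Testing for common conditionally heteroskedastic factors. \emph{Econometrica} 81, 2561--2586.

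Elliott, G., U. K. M\"uller and M. W. Watson (2015). Nearly optimal tests when a nuisance parameter is present under the null hypothesis. \emph{Econometrica} 83, 771--811.

Grauert, H. (1972). \"Uber die Deformation isolierter Singularit\"aten analytischer Mengen. \emph{Inventiones Mathematicae} 15, 171--198.

Kaji, T. (2021). Theory of weak identification in semiparametric models. \emph{Econometrica} 89, 733--763.

Kitamura, Y., G. Tripathi and H. Ahn (2004). Empirical likelihood-based inference in conditional moment restriction models. \emph{Econometrica} 72, 1667--1714.

Kruiniger, H. (2026). Large sample properties of GMM estimators under second-order identification. arXiv:2307.13475, version of August 2026.

Lavergne, P. and V. Patilea (2013). Smooth minimum distance estimation and testing with conditional estimating equations: uniform in bandwidth theory. \emph{Journal of Econometrics} 177, 47--59.

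Le Cam, L. (1986). \emph{Asymptotic Methods in Statistical Decision Theory}. Springer.

Ledoux, M. and M. Talagrand (1991). \emph{Probability in Banach Spaces}. Springer.

Li, Y., H. Lu and X. Song (2026). Kernel minimum distance estimation and testing with conditional moment restrictions: a unified framework. arXiv:2607.16605.

Newey, W. K. (1990). Efficient instrumental variables estimation of nonlinear models. \emph{Econometrica} 58, 809--837.

Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. \emph{Annals of Statistics} 24, 2399--2430.

Romano, J. P. and M. Wolf (2000). Finite sample nonparametric inference and large sample efficiency. \emph{Annals of Statistics} 28, 756--778.

Rotnitzky, A., D. R. Cox, M. Bottai and J. Robins (2000). Likelihood-based inference with singular information matrix. \emph{Bernoulli} 6, 243--284.

Sargan, J. D. (1983). Identification and lack of identification. \emph{Econometrica} 51, 1605--1633.

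Watanabe, S. (2009). \emph{Algebraic Geometry and Statistical Learning Theory}. Cambridge University Press.

Yang, K. and Y. Wu (2026). Exact global minimax risk near nonidentification. arXiv:2610.32546.

\endgroup

\appendix
\section{Proofs}\label{app}

\subsection{Auxiliary Results}

We use two elementary inequalities. For Hilbert-valued $f$, Cauchy--Schwarz gives
\begin{equation}\label{hell}
\|\E_Qf-\E_Pf\|\le d_H(P,Q)\bigl\{(\E_Q\|f\|^2)^{1/2}+(\E_P\|f\|^2)^{1/2}\bigr\}.
\end{equation}
In any dimension, Pinsker's inequality gives
\begin{equation}\label{pinsker}
\TV\bigl(N(a,I+G),N(0,I)\bigr)\le|a|+2|G|.
\end{equation}
Indeed, the Kullback--Leibler divergence is at most $(|a|^2+|G|^2)/2$ when $|G|\le1/2$, and the bound is trivial otherwise.

\begin{lemma}\label{l:max}
Let $\mu^{(N)}(\theta)$ be the average of $\Phi(W_i,\theta)$ over $N$ independent draws from $Q$. For every $\theta\in\Theta$ and $r>0$,
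\[
\E\sup_{\theta'\in\Theta,\,|\theta'-\theta|\le r}\|(\mu^{(N)}-\mu_Q)(\theta')-(\mu^{(N)}-\mu_Q)(\theta)\|\le C_p\,r\,(\E_QB^2/N)^{1/2}.
\]
In particular, $\E\sup_\Theta\|\mu^{(N)}-\mu_Q\|\le(1+C_p\diam\Theta)(\E_QB^2/N)^{1/2}$.
\end{lemma}

\begin{proof}
Symmetrize with Rademacher signs $\epsilon_i$ and condition on the data. In a Hilbert space, the sub-Gaussian norm of $\|\sum_i\epsilon_ix_i\|$ is at most $C(\sum_i\|x_i\|^2)^{1/2}$ (Ledoux and Talagrand, 1991, Chapter 4). The increments of $N^{-1}\sum_i\epsilon_i\Phi(W_i,\cdot)$ therefore have sub-Gaussian norm at most $CN^{-1}(\sum_iB(Z_i)^2)^{1/2}|\theta'-\theta''|$. The index set has $s$-covering number at most $(3r/s)^p$ for $s\le r$. Dudley's chaining bound, whose proof is the same for norms of increments, and Jensen's inequality finish the proof.
\end{proof}

\begin{lemma}\label{l:clt}
Let $\zeta_1,\dots,\zeta_N$ be i.i.d.\ centered Euclidean vectors with covariance $\Omega$, and let $\xi$ be an independent standard normal vector. For an absolute constant $C$ and every $s>0$, the law of $N^{-1/2}\sum_i\zeta_i+s\xi$ is within $Cs^{-3}N^{-1/2}\E|\zeta_1|^3$ of $N(0,\Omega+s^2I)$ in total variation.
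\end{lemma}

\begin{proof}
For a Borel set $U$, let $F(x)=\Pr(x+s\xi\in U)$. Differentiating the Gaussian density shows that the third derivative of $F$ in direction $y$ is at most $Cs^{-3}|y|^3$ in absolute value. Replace the $\zeta_i$ one at a time by independent $\zeta_i^*\sim N(0,\Omega)$. The first two Taylor terms cancel in expectation, so each replacement costs at most $Cs^{-3}N^{-3/2}(\E|\zeta_1|^3+\E|\zeta_1^*|^3)$. Finally, $\E|\zeta_1^*|^3\le C(\operatorname{tr}\Omega)^{3/2}\le C\E|\zeta_1|^3$.
\end{proof}

The next lemma applies Hironaka--Grauert division to series with coefficients in a Banach space.

\begin{lemma}\label{l:div}
Let $E$ be a real Banach space and let $\mathcal L\subset E^*$ separate its points. Let $f$ be an $E$-valued map that is analytic near $u_0\in\R^N$. Then there are $d\ge0$, functionals $\lambda_1,\dots,\lambda_d\in\mathcal L$ and $E$-valued analytic maps $a_1,\dots,a_d$ such that, near $u_0$,
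\begin{equation}\label{div}
f(u)=\sum_{j=1}^d\lambda_j(f(u))\,a_j(u),
\end{equation}
and $a_1(u_0),\dots,a_d(u_0)$ are linearly independent.
\end{lemma}

\begin{proof}
Take $u_0=0$. Let $\mathfrak a$ be the ideal of convergent real power series generated by $\{\lambda\circ f:\lambda\in\mathcal L\}$. If $\mathfrak a=0$, then $f=0$ near $0$ and $d=0$ works.

Otherwise choose $w\in(0,\infty)^N$ with rationally independent entries. For a nonzero series $g$, let $\nu(g)$ be the exponent $\alpha$ in its support that minimizes $w'\alpha$. The set $\Lambda=\{\nu(g):0\neq g\in\mathfrak a\}$ is stable under adding elements of $\mathbb N^N$. By Dickson's lemma it is a finite union of sets $\alpha_j+\mathbb N^N$, $1\le j\le s$. Partition it into sets $\Lambda_j\subset\alpha_j+\mathbb N^N$. Choose $g_j=u^{\alpha_j}+h_j\in\mathfrak a$ such that every exponent of $h_j$ has larger weight than $\alpha_j$.

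For a series $F=\sum F_\alpha u^\alpha$, put $\|F\|_{(t)}=\sum\|F_\alpha\|t^{w'\alpha}$. By dominated convergence we can fix $t>0$ so small that $\|f\|_{(t)}<\infty$ and $\|h_j\|_{(t)}\le t^{w'\alpha_j}/2$ for all $j$. Sorting the terms of an $E$-valued series by their exponents gives
\[
F=\sum_{j=1}^su^{\alpha_j}q_j(F)+q_0(F),\qquad\sum_{j=1}^st^{w'\alpha_j}\|q_j(F)\|_{(t)}\le\|F\|_{(t)},
\]
where $q_0(F)$ has no exponent in $\Lambda$. The linear operator $SF=\sum_{j\ge1}h_jq_j(F)$ has norm at most $1/2$. With $F=(I+S)^{-1}f$ we obtain $f=\sum_{j\ge1}g_jq_j(F)+q_0(F)$.

For $\lambda\in\mathcal L$, the series $\lambda\circ q_0(F)$ lies in $\mathfrak a$ and has no exponent in $\Lambda$, so it vanishes. Hence $q_0(F)=0$. Each $g_j$ is a finite combination of series $\lambda\circ f$ with analytic coefficients, which gives \eqref{div}.

Now take $d$ minimal. Put $g=(\lambda_j\circ f)_{j\le d}$ and $G(u)=(\lambda_i(a_j(u)))_{i,j}$, so that $g=Gg$. If the $a_j(0)$ were dependent, then $y'G(0)=0$ for some $y\neq0$. The identity $y'(I-G(u))g(u)=0$ has coefficient vector $y'$ at $u=0$. Near $0$ it would express one component of $g$ as an analytic combination of the others, contradicting minimality.
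\end{proof}

\begin{lemma}\label{l:tilt}
Under Assumptions \ref{a:basic} and \ref{a:center}, there are $\eta_0,C>0$, independent of $n$, with the following property. If $\eta=\|m_n(\theta,\delta)\|_4\le\eta_0$, there is a law $Q_{\theta,\delta}$ such that $(Q_{\theta,\delta},\theta,\delta)\in\cM_n$ and, in $L^2(P_n)$,
\[
\Bigl\|\frac{dQ_{\theta,\delta}}{dP_n}-1+m_n(\theta,\delta)'\Sigma_n(\theta)^{-1}\{\rho(Z,\theta)-m_n(\theta)\}\Bigr\|_2\le C\eta^{5/4}.
\]
In particular, $d_H(Q_{\theta,\delta},P_n)\le C\eta$.
\end{lemma}

\begin{proof}
If $\eta=0$, take $P_n$. Otherwise write $m=m_n(\theta,\delta)$, $\rho=\rho(Z,\theta)$ and $\tau=\eta^{-1/4}$. Expectations are under $P_n$. Put
\[
u=\rho1\{B\le\tau\}-\E[\rho1\{B\le\tau\}\mid X],\qquad\Gamma=\E[\rho u'\mid X].
\]
Then $|u|\le2\tau$, and the conditional $L^2$ distance between $u$ and $\rho-m_n(\theta)$ is at most $C/\tau$. Hence $\Gamma=\Sigma_n(\theta)+O(1/\tau)$ uniformly in $X$. For small $\eta_0$, the operator norm of $\Gamma^{-1}$ is at most $2/c_0$.

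Let $s=-u'\Gamma^{-1}m$ and $U=\{|m(X)|\le c_0/(8\tau)\}$. Then $|s|\le1/2$ on $U$, and $P_n(U^c)\le C\tau^4\eta^4=C\eta^3$. Define
\[
dQ_{\theta,\delta}/dP_n=(1+s)1_U/P_n(U).
\]
Since $\E[s\mid X]=0$ and $\E[\rho s\mid X]=-m$, this is a probability density under which $\rho$ has conditional mean $\delta/\sqrt n$. For small $\eta_0$ it is at most $2$, so the moment bound in $\cM_n$ holds.

The density differs from $1+s1_U$ by at most $CP_n(U^c)^{1/2}\le C\eta^{3/2}$ in $L^2$. In turn, $s1_U$ differs from $-m'\Sigma_n(\theta)^{-1}(\rho-m_n(\theta))$ by at most
\[
C\|m\|_2/\tau+C\|m\|_4P_n(U^c)^{1/4}\le C\eta^{5/4}.
\]
The last claim follows from $d_H(Q,P_n)\le\|dQ/dP_n-1\|_2$.
\end{proof}

\subsection{Proofs for Section \ref{sec:est}}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
(a) Apply Lemma \ref{l:div} with $E=L^4(P_X;\R^q)$ and the functionals $g\mapsto\langle h,Tg\rangle$, $h\in\cH$. These separate points because $T$ is injective. Near each point of $\Theta\times\mathcal T$, \eqref{div} gives $\|f(u)\|_4\le C\|Tf(u)\|$. A finite cover gives Assumption \ref{a:finite}(i).

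For part (ii), use \eqref{div} at $u_0=\lim(\theta_n,\tau_n)$. Let $V_n$ have columns $a_j(\theta_n,\tau_n)$, and let $b_n(\theta)$ have entries $\lambda_j(m_n(\theta))$. Then $|b_n(\theta)|\le C\|m_n(\theta)\|_2$, and the $a_j$ are Lipschitz near $u_0$. This gives the required bound. If the lemma gives $d=0$, any nonzero column with $b_n=0$ will do.

(b) Let the columns of $V_n=V$ be a basis for the span of the derivatives of $m$ at $\theta_0$ of orders at most $L$. Let $Vb(\theta)$ be the Taylor polynomial of order $L$. The remainder $r(\theta)$ satisfies
\[
\|r(\theta)\|_4\le C|\theta-\theta_0|^{L+1}\le C|\theta-\theta_0|\,\|m(\theta)\|_2,
\]
which gives part (ii). On the finite-dimensional span of $V$ we have $\|Tg\|\ge c\|g\|_4$. Hence $\|Tm(\theta)\|\ge c\|m(\theta)\|_4-C\|r(\theta)\|_4$, which gives part (i) near $\theta_0$. On the rest of $\Theta$, part (i) follows from continuity, compactness and injectivity of $T$.
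\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:necessary}]
Along a subsequence there are points $\theta_n'$ with $|\theta_n'-\theta_n|\ge2c$ and $\|m_n(\theta_n')\|_2=O(n^{-1/2})$. By Assumption \ref{a:finite}(i), the same bound holds in $L^4$. Lemma \ref{l:tilt} gives $(Q_n,\theta_n',0)\in\cB_n(R)$ for some $R$. The Hellinger affinity of $Q_n^{\otimes n}$ and $P_n^{\otimes n}$ is at least $(1-R^2/(2n))^n$, so their total variation distance is bounded away from one. No estimate lies at distance less than $c$ from both $\theta_n$ and $\theta_n'$. The claim follows after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:valid}]
(i) Constants here depend only on $p$ and $C_0$. We use $n_1\ge n/(2\kappa)$, $n_2\ge n/2$ and $\kappa^5\le n$. Since $\mu_Q(\theta)=n^{-1/2}\E_Q[K(\cdot,X)\delta(X)]$, we have $\E\|\wt\mu(\theta)\|^2\le C\kappa/n$. Markov's inequality gives $Q(\theta\notin\wt\Theta)\le C/\kappa$.

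Now work on the event $U=\{\theta\in\wt\Theta,\ \diam\wt\Theta^+\le\kappa^{-3}\}$, where $|\wt\theta-\theta|\le\kappa^{-3}$. Condition on the blocks of stages $\kappa'\ge\kappa$, and apply Lemma \ref{l:clt} to $A^{-1}Y$ with $s=\kappa^{-1/2}$. The law of $Y$ is within $C\kappa^{3/2}/\sqrt n\le C/\kappa$ of the normal law with the same mean and covariance.

The mean of $Y$ exceeds $v(\theta,\delta)$ by
\[
\sqrt{n_2}\,A\Pi\bigl\{(\wt\mu-\mu_Q)(\theta)-(\wt\mu-\mu_Q)(\wt\theta)+n^{-1/2}(\E_Q-\wt\E)[K(\cdot,X)\delta(X)]\bigr\}.
\]
The operator norm of $A$ is at most $\sqrt\kappa$. By Lemma \ref{l:max}, the expected norm of this difference on $U$ is at most $C\kappa(\kappa^{-3}+n^{-1/2})\le C/\kappa$.

The covariance of $Y$ is $I+A\Pi(\Omega^*-\wt\Omega)\Pi A$, where $\Omega^*$ is the covariance of $\Phi(W,\wt\theta)$ under $Q$ with $\wt\theta$ held fixed. Replacing $\wt\theta$ by $\theta$ in both second moments gives
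\[
\|\Omega^*-\wt\Omega\|\le\|\mu_Q(\wt\theta)\|^2+2\kappa^{-3}(\E_QB^2+\wt\E B^2)+\|(\wt\E-\E_Q)[\Phi(W,\theta)\otimes\Phi(W,\theta)]\|.
\]
Here $\|\mu_Q(\wt\theta)\|\le C(\kappa^{-3}+n^{-1/2})$. On $U$ the expected distance of the covariance from $I$ is therefore at most $C\kappa(\kappa^{-3}+\sqrt{\kappa/n})\le C/\kappa$. Inequality \eqref{pinsker} completes part (i).

(ii) We show by induction from the smallest stage that, given the earlier blocks and given that stage $\kappa$ is reached, the risk is at most $\gamma-C_1/\kappa$. Condition also on the block of stage $\kappa$, and note that $\gamma-2C_1/\kappa\ge0$.

If the procedure stops, the risk is at most $\gamma-2C_1/\kappa+e_\kappa$, whether or not $\theta\in\wt\Theta$. If it does not stop, the risk is at most $\gamma-C_1/(\kappa/2)$ by induction, or is zero after the last stage. In all cases it is at most $\gamma-2C_1/\kappa+e_\kappa$. Since $e_\kappa$ is independent of the earlier blocks, part (i) closes the induction.
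\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\kappa_n$ be the largest $\kappa\in\cK_n$ with $D_n(\kappa^3/2)\le\kappa^{-3}$. By Assumption \ref{a:id} it exists for large $n$ and tends to infinity. Set
\[
M_n=\kappa_n^2\le n^{2/25},\qquad N_n=\{\theta\in\Theta:\|m_n(\theta)\|_2\le C_2M_n/\sqrt n\},
\]
where $C_2$ is a sufficiently large constant. For large $n$ we have $\theta_n\in N_n$, $\diam N_n\le\kappa_n^{-3}$ and $\cS_n\subset N_n\times\cD$. Also $\cI_n\to\cI=\E[V'\Sigma^{-1}V]\succ0$. Write $|b|_n=|\cI_n^{1/2}b|$. Assumption \ref{a:finite} gives, uniformly on $N_n\times\cD$,
\begin{equation}\label{fd}
\|m_n(\theta,\delta)-V_nb_n(\theta,\delta)\|_2=o(n^{-1/2}),\qquad
\|m_n(\theta,\delta)\|_4+|b_n(\theta,\delta)|\le CM_n/\sqrt n.
\end{equation}
Indeed, $\sqrt n$ times the first quantity is at most $C\kappa_n^{-3}M_n+\|(V_n-V)c_\delta\|_2$. Consequently,
\begin{equation}\label{norms}
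\|\Sigma_n^{-1/2}m_n(\theta,\delta)\|_2=|b_n(\theta,\delta)|_n+o(n^{-1/2}).
\end{equation}
Steps 1 and 2 prove part (i), with all bounds uniform on $\cS_n$. Steps 3--6 prove part (ii).

\medskip\noindent\emph{Step 1: the least favorable laws are close to an exponential family.}
Let $\sigma=V_n'\Sigma_n^{-1}\rho(Z,\theta_n)$. Under $P_n$ it has mean zero, covariance $\cI_n$ and bounded fourth moment. Take $Q_{\theta,\delta}$ from Lemma \ref{l:tilt}, and write $b=b_n(\theta,\delta)$.

The error in that lemma is $o(n^{-1/2})$, because $M_n^{5/4}n^{-1/8}\to0$. Replacing $\Sigma_n(\theta)^{-1}\{\rho(Z,\theta)-m_n(\theta)\}$ by $\Sigma_n^{-1}\rho(Z,\theta_n)$ costs at most $C\kappa_n^{-3}M_n/\sqrt n$, by the Lipschitz bound and Assumption \ref{a:center}. With \eqref{fd} we obtain
\[
\|dQ_{\theta,\delta}/dP_n-1+b'\sigma\|_2=o(n^{-1/2}).
\]

Let $\bar\sigma$ be $\sigma1\{|\sigma|\le n^{1/4}\}$ minus its mean. Then $\|\bar\sigma-\sigma\|_2\le Cn^{-1/4}$ and $\operatorname{Var}_{P_n}\bar\sigma=\cI_n+O(n^{-1/2})$. Define the law $R_b$ by $dR_b/dP_n=\exp\{-b'\bar\sigma-\chi(b)\}$, where $\chi(b)$ is the normalizing constant. Since $|b'\bar\sigma|\le CM_nn^{-1/4}\to0$, this density tends to one uniformly and equals $1-b'\bar\sigma+O((b'\bar\sigma)^2+|b|^2)$. Therefore
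\[
\|dR_b/dP_n-1+b'\sigma\|_2\le C(|b|n^{-1/4}+|b|^2)=o(n^{-1/2}).
\]
The identity $\sqrt x-\sqrt y=(x-y)/(\sqrt x+\sqrt y)$ now yields
\[
d_H(Q_{\theta,\delta},R_b)=o(n^{-1/2}),\qquad d_H(R_b,P_n)=(\tfrac12+o(1))|b|_n+o(n^{-1/2}).
\]
By \eqref{norms}, $(Q_{\theta,\delta},\theta,\delta)\in\cB_n((1+\eps)M_n)$ for large $n$. Also $\TV(Q_{\theta,\delta}^{\otimes n_\eps},R_b^{\otimes n_\eps})\to0$.

\medskip\noindent\emph{Step 2: $\cG_n$ simulates the exponential family.}
Put $t=-\sqrt{n_\eps}\,b$ and $s=n^{-1/8}$. Draw $W_1,\dots,W_{n_\eps}$ from $R_b$ and an independent $\xi\sim N(0,I_d)$. Set
\[
S=n_\eps^{-1/2}\sum_i\bar\sigma(W_i),\qquad U=S+s^2t+s\xi.
\]
Let $\phi_s$ be the $N(0,s^2I_d)$ density. With respect to $P_n^{\otimes n_\eps}$ times Lebesgue measure, the sample and $U$ have joint density
\[
e^{t'S-n_\eps\chi(b)}\phi_s(u-S-s^2t)=\phi_s(u-S)\,e^{t'u-s^2|t|^2/2-n_\eps\chi(b)}.
\]
The conditional law of the sample given $U$ is thus free of $b$. It is a Markov kernel that maps the law of $U$ exactly to $R_b^{\otimes n_\eps}$.

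By the expansion in Step 1, under $R_b$ the vector $\bar\sigma$ has mean $-\cI_nb+O(|b|^2+|b|n^{-1/2})$, covariance $\cI_n+o(1)$ and bounded third moment. Moreover, $M_n^2/\sqrt n$, $s^2|t|$ and $s^{-3}n^{-1/2}$ all tend to zero. By Lemma \ref{l:clt} and \eqref{pinsker}, the law of $U$ is within $o(1)$ of $N(\cI_nt,\cI_n)$. This normal law is the image of \eqref{bound} under multiplication by $-\cI_n^{1/2}$. Part (i) follows.

\medskip\noindent\emph{Step 3: the stopping stage.}
It suffices to prove part (ii) along an arbitrary sequence $(Q_n,\vartheta_n,\delta_n)\in\cB_n(M_n)$. Probabilities now refer to $Q_n$. Choose an integer $j\ge0$ with $8^j\ge3/c_1$, and put $\underline\kappa_n=2^{-j}\kappa_n$.

By \eqref{hell}, $\sup_\Theta\|\mu_{Q_n}-Tm_n\|\le CM_n/\sqrt n$. By Lemma \ref{l:max}, the event $\sup_\Theta\|\wt\mu-\mu_{Q_n}\|>\kappa/\sqrt n$ has probability at most $C/\sqrt\kappa$ at stage $\kappa$. By Theorem \ref{thm:valid}(i), the event $\vartheta_n\notin\wt\Theta$ has probability at most $C_1/\kappa$. We sum these bounds over powers of two. With probability tending to one, all stages $\kappa\ge\underline\kappa_n$ satisfy
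\begin{equation}\label{good}
\vartheta_n\in\wt\Theta,\qquad\sup_\Theta\|\wt\mu-Tm_n\|\le\frac{\kappa+CM_n}{\sqrt n}\le\frac{\kappa^3}{2\sqrt n}.
\end{equation}
On this event, Assumption \ref{a:finite}(i) gives
\[
\Bigl\{\theta:\|m_n(\theta)\|_2\le\frac{\kappa^3}{2\sqrt n}\Bigr\}\subset\wt\Theta^+\subset\Bigl\{\theta:\|m_n(\theta)\|_2\le\frac{3\kappa^3}{2c_1\sqrt n}\Bigr\}.
\]
By the first inclusion and the maximality of $\kappa_n$, no stage $\kappa>\kappa_n$ stops. By the second, at stage $\underline\kappa_n$ we have $\diam\wt\Theta^+\le D_n(\kappa_n^3/2)\le\underline\kappa_n^{-3}$. Hence $\underline\kappa_n\le\wh\kappa\le\kappa_n$. At these stages \eqref{good} also gives $\wt\Theta\subset N_n$, if $C_2$ is large enough.

There are only $j+1$ such stages. In the remaining steps we may therefore fix one deterministic sequence $\kappa$ in this range and work on the event \eqref{good}. In particular, $\wt\theta\in N_n$.

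\medskip\noindent\emph{Step 4: the working mean is nearly linear in $b_n$.}
Let $\Omega_n=\E_{P_n}[\Phi(W,\theta_n)\otimes\Phi(W,\theta_n)]$, so that $\langle h,\Omega_nh\rangle=\E[h'\Sigma_nh]$. The Lipschitz bound, Chebyshev's inequality and \eqref{hell} give
\begin{equation}\label{omega}
\|\wt\Omega-\Omega_n\|=O_p(\kappa_n^{-3}+M_n/\sqrt n)=o_p(1/\kappa).
\end{equation}
For every $y\in\cH$,
\begin{equation}\label{var}
\|A\Pi y\|^2=\sup_{h\in\wt\cH}\bigl\{2\langle h,y\rangle-\langle h,\wt\Omega h\rangle-\|h\|^2/\kappa\bigr\}.
\end{equation}
By \eqref{omega}, $\wt\Omega+\kappa^{-1}I\succeq\Omega_n$ with probability tending to one. On that event, for all $f\in L^2$,
\begin{equation}\label{bdd}
\|A\Pi Tf\|^2\le\sup_h\{2\E[h'f]-c_0\|h\|_2^2\}\le\|f\|_2^2/c_0.
\end{equation}
Next, $Tm_n(\theta)=\mu_{P_n}(\theta)-\mu_{P_n}(\theta_n)$. Apply Lemma \ref{l:max} and \eqref{hell} to $\Phi(W,\theta)-\Phi(W,\theta_n)$, and apply Chebyshev's inequality and \eqref{hell} to $K(\cdot,X)\delta(X)$. Uniformly on $N_n\times\cD$,
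\begin{equation}\label{curve}
\bigl\|\wt\mu(\theta)-\wt\mu(\theta_n)-n^{-1/2}\wt\E[K(\cdot,X)\delta(X)]-Tm_n(\theta,\delta)\bigr\|
=O_p\Bigl(\frac{M_n}{\kappa_n^3\sqrt n}+\frac{M_n}n\Bigr).
\end{equation}
The right side is $O_p(\kappa_n^{-1}n^{-1/2})$, while the operator norm of $\sqrt{n_2}A$ is at most $\sqrt{n\kappa}$. Put $F=\sqrt{n_2}\,A\Pi TV_n$, a linear map from $\R^d$ to $\wt\cH$. Combining \eqref{fd}, \eqref{bdd} and \eqref{curve} gives
\begin{equation}\label{linear}
\sup_{N_n\times\cD}\|v(\theta,\delta)-v(\theta_n,0)+Fb_n(\theta,\delta)\|=o_p(1).
\end{equation}

\medskip\noindent\emph{Step 5: the working model simulates $\cG_n$.}
We first show that $\|(I-\Pi)Tf\|\to0$ in probability for each $f\in L^2$. If $f$ is bounded, then $\wt\E[K(\cdot,X)f(X)]$ lies in $\wt\cH$, and it converges to $Tf$ by Chebyshev's inequality and \eqref{hell}. The general case follows by approximation. Thus $\Pi TV_n\to TV$ in probability.

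Fix a small $\eta>0$. Choose a matrix $h$ whose $d$ columns lie in $\cH$, with $\|h-\Sigma^{-1}V\|_2\le\eta$. Then
\begin{equation}\label{inst}
\E[h'V_n]=\cI+O(\eta)+o(1),\qquad\E[h'\Sigma_nh]=\cI+O(\eta)+o(1).
\end{equation}
Insert $\Pi hb$ in \eqref{var}, and use $\wt\Omega=\Pi\wt\Omega\Pi$ and \eqref{omega}. Uniformly over unit vectors $b$,
\[
\|A\Pi TV_nb\|^2\ge2\langle hb,\Pi TV_nb\rangle-\langle hb,\wt\Omega hb\rangle-\|hb\|^2/\kappa\ge b'\cI b-C\eta-o_p(1).
\]
Since $\eta$ is arbitrary and $n_2/n\to1$, we have $F'F\succeq n_\eps\cI_n$ with probability tending to one.

On that event, $G=-\sqrt{n_\eps}\,\cI_n^{1/2}(F'F)^{-1}F'$ satisfies $GG'\preceq I_d$. Map $Y$ to $G\{Y-v(\theta_n,0)\}$ plus independent $N(0,I_d-GG')$ noise. By \eqref{linear} and \eqref{pinsker}, this kernel sends \eqref{working} to within $o_p(1)$ of \eqref{bound}, uniformly on $N_n\times\cD$.

\medskip\noindent\emph{Step 6: the window lies in $\cS_n$.}
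Let $b=b_n(\vartheta_n,\delta_n)$. With $h$ as in Step 5, define
\[
g=b'h(X)'\{\rho(Z,\vartheta_n)-\delta_n(X)/\sqrt n\}.
\]
Then $\E_{Q_n}g=0$. By \eqref{fd} and \eqref{inst},
\[
\E_{P_n}g\ge(1-C\eta-o(1))|b|_n^2-o(n^{-1/2})|b|_n.
\]
The function $h$ is bounded and $|\vartheta_n-\theta_n|\to0$. By \eqref{inst}, and by \eqref{hell} applied to $g^2$, both $\E_{P_n}g^2$ and $\E_{Q_n}g^2$ are at most $(1+C\eta+o(1))|b|_n^2$. Now apply \eqref{hell} to $g$. Since $\eta$ is arbitrary,
\[
\sqrt n\,|b|_n\le(2+o(1))M_n.
\]

If $\theta\in\wt\Theta$, then $\|\wt\mu(\theta)-\wt\mu(\vartheta_n)\|\le2\kappa/\sqrt n$. By \eqref{fd} and \eqref{curve}, with probability tending to one,
\[
\|TV_n\{b_n(\theta,\delta)-b\}\|\le C\kappa/\sqrt n\quad\text{on }\wt\Theta\times\cD.
\]
The columns of $TV$ are linearly independent, so $\sqrt n\,|b_n(\theta,\delta)-b|_n\le C\kappa=o(M_n)$. By \eqref{norms}, $\wt\Theta\times\cD\subset\cS_n$ with probability tending to one. This completes part (ii).
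\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:minimax}]
Composing any rule $\check a$ with the kernel of Theorem \ref{thm:main}(i) gives a rule for $\cG_n$. Its risk at $(\theta,\delta)$ is within $o(1)$ of the risk of $\check a$ under $Q_{\theta,\delta}$. This proves the second inequality.

On the event in Theorem \ref{thm:main}(ii), the same argument shows that the working minimax risk is at most $\mathcal R_n+o(1)$. The conditional risk of $\wh a$ exceeds its working risk by at most $e_{\wh\kappa}$. By Theorem \ref{thm:valid}(i), uniformly over $\cM_n$,
\begin{equation}\label{transfer}
\E_Q\bigl[e_{\wh\kappa}1\{\wh\kappa\ge c\sqrt{M_n}\}\bigr]\le\sum_{\kappa\in\cK_n,\ \kappa\ge c\sqrt{M_n}}C_1/\kappa\to0.
\end{equation}
Since the loss is bounded, the first inequality follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ci}]
Part (i) is Theorem \ref{thm:valid}(ii) with the indicator of noncoverage as the loss.

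For part (ii), compose $\check\psi$ with the two kernels of Theorem \ref{thm:main}. On the event in part (ii) of that theorem, the resulting rule has working noncoverage at most $\gamma-\eps+o(1)$ at radius $r_n$. A polynomial approximation of it has working noncoverage at most $\gamma-\eps/2$ at some rational radius below $r_n+e^{-n}$. On the same event, $2C_1/\wh\kappa\le\eps/2$ for large $n$. This pair is therefore among those considered, and $\wh r\le r_n+2e^{-n}$.
\end{proof}

\subsection{Proofs for Section \ref{sec:test}}

\begin{proof}[Proof of Theorem \ref{thm:size}]
The level follows from Theorem \ref{thm:valid}(ii) with the indicator of rejection as the loss.

If $Q$ violates $\mathbb H_0$, Assumption \ref{a:basic}(iii) gives $\mu_Q(\theta)\ne0$ for all $\theta$. By continuity and compactness, $\inf_\Theta\|\mu_Q\|>0$. At the first stage visited, $\kappa/\sqrt n\to0$, and $\sup_\Theta\|\wt\mu-\mu_Q\|\to0$ in probability by Lemma \ref{l:max}. Thus $\wt\Theta$ is empty with probability tending to one, and the test rejects.
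\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
Compose $\check\varphi$ with the two kernels of Theorem \ref{thm:main}, and approximate the result by a truncated polynomial. On the event in part (ii) of that theorem, this gives a test with working level at most $\gamma-\eps+o(1)$ and minimal working power at least $\beta_n-o(1)$. For large $n$ its level is below $\gamma-2C_1/\wh\kappa$. Hence $\wh\varphi$ also has minimal working power at least $\beta_n-o(1)$. By \eqref{transfer}, its actual power satisfies the same bound uniformly on $\cB_n(M_n)$.
\end{proof}

\end{document}
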